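\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title[Squares of Bounded Rank-1 Transformations]{Cartesian Squares of Bounded Rank-1 Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Cartesian square of Chacon's transformation is not loosely Bernoulli. The same holds for every weakly mixing rank-1 transformation with bounded cutting parameters and bounded runs of spacers.
\end{abstract}

\maketitle

\section{Introduction}

Two ergodic automorphisms of standard probability spaces are Kakutani equivalent if they have isomorphic induced maps. The simplest equivalence class is that of the irrational rotations. Its members are the loosely Bernoulli transformations of zero entropy. By work of Feldman \cite{Feldman} and Katok \cite{Katok}, they are characterized by the property that two typical long orbit names become equal after a small proportion of their symbols is deleted. Rank-1 transformations belong to this class, but their products need not \cite{ORW}:

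\begin{theorem}[Ornstein, Rudolph and Weiss, 1982]
Every rank-1 transformation is loosely Bernoulli. There is a rank-1 transformation $T$ such that $T\times T$ is not loosely Bernoulli.
\end{theorem}

Both behaviors occur for squares. Katok found a weakly mixing rank-1 transformation whose square is loosely Bernoulli, and Gerber found a mixing transformation of zero entropy with this property (see \cite{Gerber} for both). Ratner \cite{Ratner} proved that the square of the horocycle flow is not loosely Bernoulli. The result closest to ours is due to Kanigowski and de la Rue \cite{KR}, who gave two staircase rank-1 transformations whose product is not loosely Bernoulli. The rank-1 examples just mentioned all have unbounded parameters.

The basic example with bounded parameters is Chacon's transformation, generated by the words $W_{n+1}=W_nW_n1W_n$. It has trivial centralizer \cite{delJunco} and minimal self-joinings \cite{JRS}. Hill \cite{Hill} showed that the centralizer in the group of homeomorphisms is trivial for every non-repeating rank-1 homeomorphism, and Gao and Hill \cite{GaoHill} determined which bounded rank-1 transformations have trivial measure-theoretic centralizer. These results describe how two orbits can be compared when no symbols are deleted. Whether the square of Chacon's transformation is loosely Bernoulli is an old question about comparisons in which deletions are allowed. To our knowledge it has remained open; see \cite{Ferenczi, KR} for background.

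In this paper we answer that question in the negative. Our main result is that no weakly mixing bounded rank-1 transformation has a loosely Bernoulli square. Rigid transformations are included. The bound on the cutting parameters cannot be dropped, since Katok's example has at most one spacer at a time.

Here is the idea of the proof. Along an orbit of $T\times T$, the block structures of the two coordinates are displaced by an \emph{offset} $\delta$, which changes whenever one coordinate meets more spacers than the other. A matching of two orbit names must make their offsets $\delta$ and $\delta'$ congruent at the small scales. Offsets drift apart very slowly and can come together again, so no single scale obstructs a matching. We use two estimates that feed into each other.

First, suppose that $\delta$ and $\delta'$ disagree by an average amount $\eta$ at the first $a$ scales. Then $\delta\pm\delta'$ must fluctuate by roughly $\sqrt{\eta a}$, however the deletions are chosen. Second, these fluctuations produce a disagreement of roughly $\eta^{3/4}$ at the much smaller scale whose \emph{length} is comparable to $\sqrt a$. Since $\eta^{3/4}$ is much larger than $\eta$, disagreement passes from large scales to small ones without loss. Two independent orbits disagree at the largest scales, so they cannot be matched at the smallest.

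Two of the ingredients have precedents. Spacer counts are expressed through the digits of an odometer, as in the study of Chacon's transformation in \cite{PR}. The first estimate is in the spirit of work on how far a controlled martingale can be localized \cite{GPZ}, although we use no result from that work. Apart from the standard characterization of loose Bernoullicity, the only outside theorem needed in the proof is Burkholder's inequality for the square function.

\section{Preliminaries}

\begin{definition}
Given integers $r_n\ge2$ and $s_n(i)\geq 0$, for $n\ge0$ and $1\le i<r_n$, let $W_0=0$ and
\[
W_{n+1}=W_n1^{s_n(1)}W_n1^{s_n(2)}\cdots W_n1^{s_n(r_n-1)}W_n .
\]
If some $R\geq 2$ bounds all the $r_n$ and $s_n(i)$, the corresponding cutting and stacking transformation $T$ of a probability space $(X,\mu)$ is called a \emph{bounded rank-1 transformation}.
\end{definition}

As in \cite{Hill, GaoHill}, no spacers are placed above the last subcolumn. The stage-$n$ tower has base $B_n$ and height $h_n=|W_n|$. Let $\mathcal P_n$ be the partition of $X$ into the levels of this tower and their common complement. Each $W_n$ is an initial segment of one infinite word $W_\infty$.

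For two words of length $N$, their $\bar f$-distance is $1-k/N$, where $k$ is the greatest length of a common subsequence. Rank-1 transformations and their squares have zero entropy, so we may use the following definition \cite{Feldman, Katok, ORW}.

\begin{definition}
An ergodic transformation of zero entropy is \emph{loosely Bernoulli} if the following holds for every finite partition $\mathcal P$, every $\eps>0$, and all sufficiently large $N$. There is a set of measure greater than $1-\eps$, any two points of which have $\mathcal P$-names of length $N$ at $\bar f$-distance less than $\eps$.
\end{definition}

We can now state the main result.

\begin{theorem}
\label{thm}
If $T$ is a weakly mixing bounded rank-1 transformation, then $T\times T$ is not loosely Bernoulli. In particular, the Cartesian square of Chacon's transformation is not loosely Bernoulli.
\end{theorem}

Weak mixing is just the condition that $T\times T$ be ergodic. Since factors of loosely Bernoulli transformations are loosely Bernoulli \cite{ORW}, the theorem extends to all higher Cartesian powers of $T$.

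Fix such a $T$ for the rest of the paper. The letters $C$ and $c$ denote positive constants that depend only on $R$ and may change from line to line. The same convention applies to $O(\cdot)$. We write $\|x\|$ for the distance from $x$ to $\Z$, and $\langle\varphi\rangle_J$ for the mean of a function $\varphi$ over an interval $J\subseteq\R$.

Let $\ell_n=1/\mu(B_n)$, so that $\ell_{n+1}=r_n\ell_n$, and let $g_n=\ell_n-h_n$. The word $W_m$ is built from $\ell_m/\ell_n$ copies of $W_n$, with at most $R$ spacers between consecutive copies, and $h_m/\ell_m\to1$. Hence $0\le g_n\le R$. Put
\[
\psi_n(d)=\sum_{i=1}^d\bigl(s_n(i)-g_n\bigr)\quad(0\le d<r_n),
\qquad e_n=\max_i|s_n(i)-g_n|\le R .
\]
Copy number $d$ of $W_n$ in $W_{n+1}$ begins at position $d\ell_n+\psi_n(d)$. Taking $d=r_n-1$ gives
\begin{equation}
\label{eq:last}
\psi_n(r_n-1)=g_n-g_{n+1}.
\end{equation}
Note also that $e_n/2\le\max|\psi_n|\le Re_n$.

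We call stage $n$ \emph{active} if $e_n\ge1/(2R)$. For Chacon's transformation, $\ell_n=3^{n+1}/2$, the values of $\psi_n$ are $0,-1/2,0$, and every stage is active.

\begin{proposition}
\label{prop:active}
There are infinitely many active stages $j_1<j_2<\cdots$, and $\sum_{n\le j_a}e_n\le Ca$ for all $a\geq1$.
\end{proposition}

\begin{proof}
If $n$ is inactive, all the $s_n(i)$ equal one integer $s$. By \eqref{eq:last}, $g_{n+1}-s=r_n(g_n-s)$, which has absolute value less than $1/2$. If $n+1$ is also inactive, its spacer parameters must therefore equal $s$ too, and $e_{n+1}=r_ne_n\ge2e_n$. So the sum of $e_n$ over a run of inactive stages is at most $1/R$, which gives the stated bound.

If all large stages were inactive, the spacer parameters would eventually be constant. For large $n$ the return time to $B_n$ would then be a constant greater than $1$, contrary to weak mixing.
\end{proof}

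Let $\lambda_i=\ell_{j_i}$, and let $N_i$ be the power of $2$ in $[\lambda_i,2\lambda_i)$. Then $\lambda_1\geq1$, each ratio $\lambda_{i+1}/\lambda_i$ is an integer at least $2$, and $N_{i+1}\ge2N_i$.

\section{Initial Analysis}

For $z\in\R$, let $d_n(z)\in\{0,\dots,r_n-1\}$ be the residue of $\lfloor z/\ell_n\rfloor$ modulo $r_n$. Let $f_n(z)$ be $\psi_n(d_n(z))$ minus the average of the $r_n$ values of $\psi_n$. Thus $f_n$ has period $\ell_{n+1}$ and mean zero, and $|f_n|\le Ce_n$. Define
\[
\Psi_a=\sum_{n\le j_a}f_n .
\]

\begin{proposition}
\label{prop:psi}
The following hold.
\begin{enumerate}
\item $|\Psi_a|\le Ca$, and $\langle\Psi_a^4\rangle_J\le Ca^2$ whenever $|J|\ge\lambda_a$.
\item For $m\le m'$, the function $f_m+\dots+f_{m'}$ is constant between consecutive multiples of $\ell_m$, and its jumps have size at most $R$.
\item If $J\subseteq J'$ are intervals with $|J'|\le(1+\theta)|J|$, where $0<\theta\le4$, then $|\langle\Psi_a\rangle_J-\langle\Psi_a\rangle_{J'}|\le C\sqrt\theta$.
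\end{enumerate}
\end{proposition}

\begin{proof}
(1) The first bound follows from Proposition \ref{prop:active}. The period $\ell_{j_a+1}$ of $\Psi_a$ is at most $R\lambda_a$. For $z$ uniform in a period, the summands $f_n(z)$ are independent and centered. So the fourth moment is at most $C(\sum_{n\le j_a}e_n^2)^2\le Ca^2$.

(2) Suppose that digits $m,\dots,n-1$ return to $0$ while digit $n\le m'$ increases to $d$. By \eqref{eq:last}, the jump is
\[
(s_n(d)-g_n)-(g_m-g_n)=s_n(d)-g_m .
\]
If all the digits return to $0$, the jump is $g_{m'+1}-g_m$.

(3) Let $m$ be least with $\ell_m\ge\sqrt\theta|J|$. The integral of $f_n$ over any interval is $O(\ell_{n+1})$. So the terms with $n<m$, if there are any, contribute $O(\ell_m/|J|)=O(\sqrt\theta)$ to each mean. By (2), the sum of the other terms oscillates by $O(1/\sqrt\theta)$ on $J'$. Its means over $J$ and $J'$ differ by at most $\theta$ times this oscillation.
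\end{proof}

Next we introduce a coordinate in which the spacers are spread evenly. For an integer $u\ge0$, let $z(u)$ be $\ell_0$ times the number of $0$s in $W_\infty$ at positions $1,\dots,u$, where positions are counted from $0$. Each value of $z$ is taken at most $R+1$ times, and $z(u)<\ell_m$ when $u<h_m$.

\begin{proposition}
\label{prop:z}
Let $a\ge2$ and $u\ge0$.
\begin{enumerate}
\item If $m>n$ and $u<h_m$, then $z(u)$ modulo $\ell_n$ is determined by the atom of $\mathcal P_n$ that contains $T^uB_m$.
\item For real $t$ with $0\le t\le4\lambda_a$,
\[
z(u+\lfloor t\rfloor)=z(u)+t+\Psi_a(z(u))-\Psi_a(z(u+\lfloor t\rfloor))+O(1).
\]
In particular, $z(u+\lfloor t\rfloor)=z(u)+t+O(a)$.
\item If $\lambda_a\le L\le4\lambda_a$, then the mean over $t\in[0,L)$ of
\[
\bigl(\Psi_a(z(u+\lfloor t\rfloor))-\Psi_a(z(u)+t)\bigr)^4
\]
is at most $C(\log a)^4$.
\end{enumerate}
\end{proposition}

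\begin{proof}
(1) Each copy of $W_n$ contains $\ell_n/\ell_0$ zeros. So $z(u)\equiv z(i)$ modulo $\ell_n$ if $T^uB_m\subseteq T^iB_n$ with $0\le i<h_n$. If $T^uB_m$ lies outside the stage-$n$ tower, then $z(u)\equiv-\ell_0$.

(2) The last $0$ at or before position $u$ is at position $\sum_n(d_n\ell_n+\psi_n(d_n))$, where $d_n=d_n(z(u))$. Hence
\[
u=z(u)+\sum_n\psi_n(d_n(z(u)))+O(1).
\]
Subtract this identity from the one for $u+\lfloor t\rfloor$. The value of $z$ changes by $O(\lambda_a)$, so by Proposition \ref{prop:psi}(2) the terms with $n>j_a$ together change by $O(1)$.

(3) By (2), the two values of $f_n$ agree unless $z(u)+t$ is within $Ca$ of $\ell_n\Z$. For $n\le j_a$ this excludes a proportion at most $C\min(1,a/\ell_n)$ of $[0,L)$. Now apply Minkowski's inequality and the bound $\sum_n\min(1,a/\ell_n)^{1/4}\le C\log a$.
\end{proof}

We measure the disagreement between two offsets $x,x'\in\R$ by
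\[
Y_i(x,x')=\min\left(\Bigl\|\frac{x-x'}{\lambda_i}\Bigr\|,\Bigl\|\frac{x+x'}{\lambda_i}\Bigr\|\right),
\qquad A_a(x,x')=\sum_{i=1}^aY_i(x,x').
\]
Changing $x$ and $x'$ by a total of $D$ changes $Y_i$ by at most $\min(1,D/\lambda_i)$. It therefore changes $A_a$ by at most $C\log(2+D)$.

The next proposition says that disagreement at scale $\lambda_i$ forces oscillation at that scale, whatever the relative position of the two orbits.

\begin{proposition}
\label{prop:local}
There are constants $C_0,c_0>0$, depending only on $R$, with the following property. Let $i\le a$, let $p,q,p',q'\in\R$, and suppose that $Y=Y_i(p-q,p'-q')>0$. For either choice of sign, put
\[
H(t)=\Psi_a(p+t)-\Psi_a(q+t)\pm\bigl(\Psi_a(p'+t)-\Psi_a(q'+t)\bigr).
\]
Then $[0,C_0\lambda_i)$ contains two intervals of length $Y\lambda_i/3$ over which the means of $H$ differ by at least $c_0$.
\end{proposition}

\begin{proof}
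Write $j=j_i$, $\lambda=\lambda_i$ and $r=r_j$. Rename the four numbers $p_1,\dots,p_4$, so that $H(t)=\sum_s\sigma_s\Psi_a(p_s+t)$ with $\sigma_s=\pm1$.

We first show that one of the points $p_s/\lambda\in\R/\Z$ is at distance at least $Y/3$ from each of the other three. Suppose not, and join two points when their distance is less than $Y/3$. A graph on four vertices with no isolated vertex has a perfect matching or is a star. In both cases the points split into two pairs whose two distances have sum less than $Y$. Put $x=p-q$ and $x'=p'-q'$. For the pairing $\{p,q\},\{p',q'\}$ and the pairing $\{p,p'\},\{q,q'\}$, that sum is at least $\|(x-x')/\lambda\|$. For the remaining pairing it is at least $\|(x+x')/\lambda\|$. This contradicts the definition of $Y$.

Since $j$ is active, $\max|\psi_j|\ge1/(4R)$, while $\psi_j(0)=0$. By Parseval's identity there is an $r$-th root of unity $\omega\ne1$ such that $\alpha=r^{-1}\sum_d\omega^{-d}\psi_j(d)$ satisfies $|\alpha|\ge c$. For an integer $\Lambda\ge2$ and a function $\varphi$, define
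\[
\varphi^*(t)=\frac1{\Lambda r}\sum_{d=0}^{\Lambda r-1}\omega^{-d}\varphi(t+d\lambda).
\]
For $n<j$ the function $f_n$ has period $\lambda$, so $f_n^*=0$. Also $f_j^*(t)=\alpha\omega^{\lfloor t/\lambda\rfloor}$.

Now let $\varphi=\sum_{j<n\le j_a}f_n$. On an interval of length $\Lambda r\lambda$, the oscillation of $\varphi$ is $O(\log\Lambda)$. Indeed, only $O(\log\Lambda)$ of its terms have $\ell_n<\Lambda r\lambda$, and Proposition \ref{prop:psi}(2) controls the sum of the others. Subtracting a constant from $\varphi$ does not change $\varphi^*$. Moreover, $\varphi$ is constant between consecutive multiples of $r\lambda$, so the terms defining $\varphi^*(t)$ cancel in groups of $r$, apart from at most two incomplete groups. Hence $\varphi^*=O(\Lambda^{-1}\log\Lambda)$, and
\[
H^*(t)=\Theta(t)+O(\Lambda^{-1}\log\Lambda),\qquad
\Theta(t)=\alpha\sum_{s=1}^4\sigma_s\omega^{\lfloor(p_s+t)/\lambda\rfloor}.
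\]

The isolated point found above gives a $t_0\in[\lambda,2\lambda)$ at which $\Theta$ jumps by $|\alpha||\omega-1|\ge c$, with no other jump at distance less than $Y\lambda/3$. So on an interval $J$ of length $Y\lambda/3$ adjacent to $t_0$, the function $\Theta$ is a constant of modulus at least $2c_0$, for some $c_0$ depending only on $R$. Fix $\Lambda$, depending only on $R$, so large that $|\langle H^*\rangle_J|\ge c_0$. This mean is an average of the numbers $\omega^{-d}\langle H\rangle_{J+d\lambda}$, and $\sum_d\omega^{-d}=0$. Therefore two of the means $\langle H\rangle_{J+d\lambda}$ differ by at least $c_0$. Take $C_0=\Lambda R+3$.
\end{proof}

\section{Further Analysis}

\subsection{Tight Intervals}

Let $L$ be a power of $2$. A \emph{matching} of length $L$ is a pair of integer sequences
\[
0\le t_0<t_1<\dots<t_L,\qquad 0\le t'_0<t'_1<\dots<t'_L .
\]
An interval of indices $I=[\nu_0,\nu_1)\subseteq[0,L)$ determines the real intervals $\bar I=[t_{\nu_0},t_{\nu_1})$ and $\bar I'=[t'_{\nu_0},t'_{\nu_1})$. Both have length at least $|I|$. We say that $I$ is \emph{$\gamma$-tight} if
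\[
|\bar I|+|\bar I'|-2|I|\le\gamma|I| .
\]
The left side is non-negative and additive in $I$. Summing it over the maximal dyadic intervals that are not $\gamma$-tight gives the following fact.

\begin{fact}
\label{fact:max}
If $[0,L)$ is $\eps$-tight, then the proportion of indices that lie in some dyadic interval which is not $\gamma$-tight is at most $\eps/\gamma$.
\end{fact}

We will also use the weak type inequality for the square function.

\begin{fact}[{Burkholder \cite[Theorem 3.1]{Burkholder}}]
\label{fact:burk}
Let $M$ be the final value of a finite martingale starting at $0$, and let $S^2$ be the sum of the squares of its increments. Then $\Prob(S>s)\le3\E|M|/s$ for all $s>0$.
\end{fact}

\subsection{The Function $V$}

Fix $a$, real numbers $p,q,p',q'$, a sign $\sigma=\pm1$, and a matching of length $N_a$. Put
\[
F(t)=\Psi_a(p+t)-\Psi_a(q+t),\qquad F'(t)=\Psi_a(p'+t)-\Psi_a(q'+t).
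\]
For an interval of indices $I$, define
\[
V(I)=\langle F\rangle_{\bar I}+\sigma\langle F'\rangle_{\bar I'} .
\]
The following lemma is the main estimate. It is essential that $c_1$ does not depend on $\eta$.

\begin{lemma}
\label{lem:main}
There is a $c_1>0$, depending only on $R$, such that for every $\eta\in(0,1/2)$ there are $\eps\in(0,1)$ and $a_0$ with the following property. Suppose that $a\ge a_0$, that $[0,N_a)$ is $\eps$-tight, and that $A_a(p-q,p'-q')\ge\eta a$. Then for every $\beta\in\R$,
\[
\frac1{N_a}\sum_{\nu<N_a}|V(\{\nu\})-\beta|\ge c_1\sqrt{\frac{\eta a}{\log(1/\eta)}} .
\]
\end{lemma}

\begin{proof}
Let $\nu$ be uniformly distributed in $[0,N_a)$. We first approximate $V(\{\nu\})$ by a martingale, and then bound its square function from below.

Call a dyadic interval \emph{live} if it has more than one element and every dyadic interval containing it, itself included, is $1$-tight. Let $I_\nu$ be the largest dyadic interval containing $\nu$ that is not live. For a live interval $I$ with halves $I^-$ and $I^+$, put
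\[
\Delta(I)=\frac{V(I^+)-V(I^-)}2,\qquad D(I)=\frac{V(I^+)+V(I^-)}2-V(I).
\]
Since $|\bar I|\le4|\bar I^\pm|$, and likewise for the primed intervals, Proposition \ref{prop:psi}(3) gives $|\Delta(I)|\le C$. We have
\[
V(I_\nu)=V([0,N_a))+M+\sum D(I),\qquad M=\sum\pm\Delta(I).
\]
Here both sums run over the live intervals containing $\nu$, and the sign records which half contains $\nu$. Thus $M$ is the final value of a martingale starting at $0$, with $S^2=\sum\Delta(I)^2$.

\begin{claim}
\label{claim:drift}
We have $\E\bigl|V(\{\nu\})-V([0,N_a))-M\bigr|\le C\sqrt{\eps a}$. Also, $|D(I)|\le C\gamma$ if $I$ is live and $\gamma$-tight.
\end{claim}

Put $\rho(I)=|\bar I|/|I|$. The contribution of $F$ to $D(I)$ is
\[
\left(\frac12-\frac{|\bar I^+|}{|\bar I|}\right)\bigl(\langle F\rangle_{\bar I^+}-\langle F\rangle_{\bar I^-}\bigr).
\]
The first factor has absolute value at most $|\rho(I^+)-\rho(I^-)|$, and the second is $O(1)$. The contribution of $F'$ is similar. This proves the second assertion.

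The values of $\rho$ on the dyadic intervals containing $\nu$, down to $I_\nu$, form a martingale. It takes values in $[1,3]$ and has mean at most $1+\eps$. Hence
\[
\E\sum\bigl(\rho(I^+)-\rho(I^-)\bigr)^2\le4\E(\rho(I_\nu)-1)^2\le8\eps .
\]
For live $I$ we have $|\bar I^+||\bar I^-|/|\bar I|\ge|I|/8$. Orthogonality of martingale differences for Lebesgue measure on $[t_0,t_{N_a})$, together with Proposition \ref{prop:psi}(1), therefore gives
\[
\E\sum\bigl(\langle F\rangle_{\bar I^+}-\langle F\rangle_{\bar I^-}\bigr)^2\le\frac8{N_a}\int_{t_0}^{t_{N_a}}F^2\le Ca .
\]
The same estimates hold for $F'$. By the Cauchy--Schwarz inequality, $\E|\sum D(I)|\le C\sqrt{\eps a}$.

Finally, $V(I_\nu)$ and $V(\{\nu\})$ both have second moment at most $Ca$, by Jensen's inequality. By Fact \ref{fact:max}, they differ with probability at most $\eps$. So the mean of their absolute difference is at most $C\sqrt{\eps a}$. This proves Claim \ref{claim:drift}.

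Fix an integer $k_0\ge1$ with $2^{k_0}\ge C_0$. Let $k=\lceil C_1\log(1/\eta)\rceil$, where $C_1$ is a large constant depending only on $R$. Write $Y_i=Y_i(p-q,p'-q')$, and call $i$ \emph{useful} if $k\le i\le a-k_0$ and $Y_i\ge\eta/2$. For useful $i$, let $S_i$ be the part of $S^2$ that comes from intervals whose lengths are $2^{k_0-l}N_i$ with $0\le l<k$. Then $0\le S_i\le Ck$.

\begin{claim}
\label{claim:square}
There is a $\gamma>0$, depending on $\eta$ and $R$, such that $\E(S_i\mid\nu\in I)\ge cY_i$ whenever $i$ is useful and $I$ is a live $\gamma$-tight interval of length $2^{k_0}N_i$.
\end{claim}

Let $\nu_0$ be the left endpoint of $I$, and cut $I$ into $2^k$ equal pieces. Every dyadic interval between $I$ and a piece is $2^k\gamma$-tight. We take $2^k\gamma\le1$, so that the martingale is not stopped during these $k$ steps. Put
\[
H(t)=F(t_{\nu_0}+t)+\sigma F'(t'_{\nu_0}+t).
\]
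Let $Q$ be a piece, and regard $Q-\nu_0$ as a real interval. Its endpoints are within $2^k\gamma|Q|$ of those of $\bar Q-t_{\nu_0}$ and of $\bar Q'-t'_{\nu_0}$. Apply Proposition \ref{prop:psi}(3), comparing each of two such intervals with their convex hull. It gives $V(Q)=\langle H\rangle_{Q-\nu_0}+O(\sqrt{2^k\gamma})$. By Claim \ref{claim:drift}, the total increment of the martingale from $I$ to $Q$ is therefore
\[
\langle H\rangle_{Q-\nu_0}-V(I)+O\bigl(\sqrt{2^k\gamma}+k2^k\gamma\bigr).
\]
Choose $\gamma$ so that this error is at most $c_0/8$.

Proposition \ref{prop:local} applies to $H$. It gives two intervals in $[0,|I|)$, of length $Y_i\lambda_i/3\geq\eta\lambda_i/6$, over which the means of $H$ differ by at least $c_0$. The pieces have length at most $2^{k_0+1-k}\lambda_i$. If $C_1$ is large enough, the translated pieces contained in either interval cover at least half of it. By Proposition \ref{prop:psi}(3), we may also arrange that the mean of $H$ over their union is within $c_0/8$ of its mean over the interval.

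We thus have two families of pieces, each making up a proportion at least $cY_i$ of $I$, over which the averages of the martingale increment differ by at least $c_0/2$. One of these averages has absolute value at least $c_0/4$. So the increment has conditional second moment at least $cY_i$. That second moment equals $\E(S_i\mid\nu\in I)$, which proves Claim \ref{claim:square}.

For large $a$, the sum of $Y_i$ over the useful $i$ is at least $\eta a/4$. Choose a residue class modulo $k$ whose useful members contribute at least $\eta a/(4k)$, and consider only those $i$. The corresponding sums $S_i$ involve disjoint sets of lengths. Let $\hat S_i$ be the conditional expectation of $S_i$ given the dyadic interval of length $2^{k_0}N_i$ containing $\nu$. The variables $S_i-\hat S_i$ are orthogonal, so their sum has second moment at most $Ck^2a$.

Take $\eps\le\gamma/4$. With probability at least $3/4$, every dyadic interval containing $\nu$ is $\gamma$-tight, and then $\sum\hat S_i\ge c\eta a/k$. By Chebyshev's inequality, if $a$ is large then $S^2\ge c\eta a/k$ with probability at least $1/2$. Fact \ref{fact:burk} now gives
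\[
\E|M|\ge c\sqrt{\eta a/k}.
\]
Since $\E M=0$, we have $\E|M-\beta'|\ge\E|M|/2$ for every real $\beta'$. The lemma follows from Claim \ref{claim:drift} once $\eps$ is small enough in terms of $\eta$.
\end{proof}

\subsection{The Offsets $\delta$ and $\delta'$}

We now return to the word $W_\infty$. Given integers $p,q,p',q'\ge0$ and a matching, define
\[
\delta(\nu)=z(p+t_\nu)-z(q+t_\nu),\qquad\delta'(\nu)=z(p'+t'_\nu)-z(q'+t'_\nu).
\]
We write $\E_I$ for the average over $\nu\in I$.

\begin{lemma}
\label{lem:offset}
Let $I$ be an interval of $N_a$ indices, where $a\geq 2$.
\begin{enumerate}
\item If $I$ is $1$-tight, then $\E_I(\delta-\E_I\delta)^4\le Ca^2$, and likewise for $\delta'$.
\item For every $\eta\in(0,1/2)$ there are $\eps\in(0,1)$ and $a_0\geq2$ with the following property. Suppose that $a\ge a_0$, that $I$ is $\eps$-tight, and that $A_a(\delta(\nu),\delta'(\nu))\ge\eta a$ for some $\nu\in I$. Then for both signs and every $\beta\in\R$,
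\[
\E_I|\delta\pm\delta'-\beta|\ge c\sqrt{\frac{\eta a}{\log(1/\eta)}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By renumbering the indices and translating $p,q,p',q'$, we may assume that $I=[0,N_a)$ and $t_0=t'_0=0$. Form the functions $F$ and $F'$ of the last subsection from the real numbers $z(p),z(q),z(p'),z(q')$. Since $\lambda_a\le|\bar I|\le4\lambda_a$, Proposition \ref{prop:z} gives
\[
z(p+\lfloor t\rfloor)-z(q+\lfloor t\rfloor)=\text{constant}-F(t)+G(t)\qquad(t\in\bar I),
\]
where $\langle G^4\rangle_{\bar I}\le C(\log a)^4$. The left side equals $\delta(\nu)$ on $[t_\nu,t_\nu+1)$. These unit intervals cover at least half of $\bar I$, so (1) follows from Proposition \ref{prop:psi}(1).

For (2), note that $t_{\nu+1}=t_\nu+1$ and $t'_{\nu+1}=t'_\nu+1$ for all but $\eps N_a$ indices. Average the last display, and its primed counterpart, over the unit intervals. On the exceptional indices use the Cauchy--Schwarz inequality. For a suitable constant $\beta_0$ we obtain
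\[
\E_I\bigl|\delta(\nu)+\sigma\delta'(\nu)+V(\{\nu\})-\beta_0\bigr|\le C\log a+C\sqrt{\eps a}.
\]
By Proposition \ref{prop:z}(2), $\delta$ and $\delta'$ vary by $O(a)$ on $I$. Hence, for large $a$,
\[
A_a\bigl(z(p)-z(q),z(p')-z(q')\bigr)\ge\eta a-C\log a\ge\eta a/2 .
\]
Apply Lemma \ref{lem:main} with $\eta/2$. Then decrease $\eps$ and increase $a_0$ so that the two error terms are negligible.
\end{proof}

\subsection{The Function $U_i$}

We next turn fluctuation over a long interval into disagreement at a much smaller scale. Given $\eta$, put $\kappa=\sqrt\eta$. For large $i$, let $a(i)$ be the power of $2$ in $(\kappa\lambda_i^2/2,\kappa\lambda_i^2]$. Define a function of the index $\nu$ by
\[
U_i=Y_i(\delta,\delta')-200\eta\left(\Bigl\|\frac{2\delta}{\lambda_i}\Bigr\|-\frac18\right).
\]
The second term allows for the case that $2\delta$ is close to a multiple of $\lambda_i$, where our argument gives no lower bound on $Y_i$.

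\begin{lemma}
\label{lem:U}
If $\eta$ is small enough in terms of $R$, then $\E_IU_i\ge0$ whenever $I$ satisfies the hypotheses of Lemma \ref{lem:offset}(2) with $a=a(i)$.
\end{lemma}

\begin{proof}
Let $\xi_\pm=(\delta\pm\delta')/\lambda_i$, let $\bar\xi_\pm=\E_I\xi_\pm$, and let $Z_\pm=\xi_\pm-\bar\xi_\pm$. Lemma \ref{lem:offset}(1) gives $\E_IZ_\pm^4\le C\kappa^2$. Note that $2\delta/\lambda_i=\xi_++\xi_-$.

If $\|\bar\xi_++\bar\xi_-\|<1/10$, then $\E_I\|2\delta/\lambda_i\|\le1/10+C\sqrt\kappa\le1/8$, and we are done. Otherwise one of $\|\bar\xi_+\|$ and $\|\bar\xi_-\|$ is at least $1/20$. The two cases are alike, so assume that $\|\bar\xi_+\|\ge1/20$. It suffices to show that $\E_IY_i\ge100\eta$.

Let $\mathcal B$ be the set of indices at which $\max(|Z_+|,|Z_-|)>1/100$. By the inequalities of Markov and H\"older,
\[
\E_I\bigl((1+|Z_-|)\mathbf 1_{\mathcal B}\bigr)\le C\kappa^2=C\eta .
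\]
If $\|\bar\xi_-\|\ge1/50$, then $Y_i\ge1/100$ outside $\mathcal B$, which is enough. If not, let $\beta$ be the integer nearest to $\bar\xi_-$. Outside $\mathcal B$ we have $|\xi_--\beta|\le3/100<\|\xi_+\|$, and so $Y_i=|\xi_--\beta|$. By Lemma \ref{lem:offset}(2),
\[
\E_IY_i\ge\E_I|\xi_--\beta|-C\eta\ge\frac{c\,\eta^{3/4}}{\sqrt{\log(1/\eta)}}-C\eta .
\]
The constants do not depend on $\eta$, so this exceeds $100\eta$ when $\eta$ is small.
\end{proof}

\section{Proof of the Main Theorem}

We now prove Theorem \ref{thm}.

\begin{proof}
Fix $\eta<1/150$ as in Lemma \ref{lem:U}, and take the corresponding $\eps$ and $a_0$ from Lemma \ref{lem:offset}. These depend only on $R$. Let $b_0$ be a large power of $2$, to be chosen in terms of $R$, and let $n=j_{b_0}$.

Suppose that $T\times T$ is loosely Bernoulli. Let $K\ge b_0$ be a very large power of $2$, and put
\[
N=N_K+\lfloor\eps^2N_K/4\rfloor,\qquad m=j_K+10 .
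\]
A point of $X$ lies in a level $T^uB_m$ with $0\le u\le h_m-N$ with probability at least $0.99$. Its $\mathcal P_n$-name of length $N$ then depends only on $u$. Let $\Omega$ be the set of integer quadruples $(p,q,p',q')\in[0,h_m-N]^4$ for which the $\mathcal P_n\times\mathcal P_n$-names of length $N$ determined by $(p,q)$ and $(p',q')$ are at $\bar f$-distance less than $\eps^2/10$. By loose Bernoullicity, $|\Omega|\ge\ell_m^4/2$ when $K$ is large.

For each quadruple in $\Omega$, the two names have a common subsequence with $N_K+1$ terms. Fix one. Its positions form a matching of length $N_K$ for which $[0,N_K)$ is $(\eps^2/2)$-tight. Choose a quadruple uniformly from $\Omega$ and, independently, an index $\nu$ uniformly from $[0,N_K)$. We regard $\delta=\delta(\nu)$ and $\delta'=\delta'(\nu)$ as random variables. By Proposition \ref{prop:z}(1), $\delta\equiv\delta'$ modulo $\ell_n$. Hence we always have
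\begin{equation}
\label{eq:zero}
A_{b_0}(\delta,\delta')=0 .
\end{equation}

Let $\mathcal T$ be the event that every dyadic interval containing $\nu$ is $\eps$-tight. By Fact \ref{fact:max}, $\Prob(\mathcal T)\ge1/2$. For each power of two $b\in[b_0,K]$, let $\mathcal E_b$ be the event that $\mathcal T$ occurs, that $A_b(\delta,\delta')<\eta b$, and that $A_a(\delta,\delta')\ge\eta a$ for every power of two $a\in(b,K]$. By \eqref{eq:zero}, these events cover $\mathcal T$. We will show that
\begin{equation}
\label{eq:goal}
\Prob(\mathcal E_b)\le C/b .
\end{equation}
Summing over $b$ then gives $1/2\le2C/b_0$, a contradiction when $b_0$ is large.

We need two estimates on the distribution of the offsets. Each quadruple has probability at most $2\ell_m^{-4}$. Given the quadruple, $t_\nu$ takes each of its at most $N$ values with probability $1/N_K$. It follows that $(p+t_\nu,q+t_\nu)$ takes each value with probability at most $4\ell_m^{-2}$, and likewise for the primed pair. Put
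\[
\delta_0=z(p)-z(q),\qquad\delta'_0=z(p')-z(q').
\]
Since $z$ is at most $(R+1)$-to-one, the laws of $\delta$ and of $(\delta_0,\delta_0')$ modulo $\ell_m$ are at most $C$ times the uniform laws on $\ell_0\Z/\ell_m\Z$ and its square.

Let $\varphi$ be a Lipschitz function of mean zero on $(\R/\Z)^d$, and let $x$ be uniform on $[0,\ell_m)^d$. For $i'<i\le K$, cutting into cubes of side $\lambda_{i'}$ shows that the covariance of $\varphi(x/\lambda_i)$ and $\varphi(x/\lambda_{i'})$ is at most a constant times $\lambda_{i'}/\lambda_i$. Rounding $x$ to $(\ell_0\Z)^d$ changes any sum of these terms by a bounded amount. Now $\|2x\|$ has mean $1/4$, and $\min(\|x-x'\|,\|x+x'\|)$ has mean $1/6$. So for every $\mathcal I\subseteq\{1,\dots,b\}$,
\begin{equation}
\label{eq:lln}
\E\Bigl(\sum_{i\in\mathcal I}\bigl(\|2\delta/\lambda_i\|-\tfrac14\bigr)\Bigr)^2\le Cb,\qquad
\E\Bigl(\sum_{i\in\mathcal I}\bigl(Y_i(\delta_0,\delta_0')-\tfrac16\bigr)\Bigr)^2\le Cb .
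\end{equation}

Next, let $D=|\delta-\delta_0|+|\delta'-\delta'_0|$. By Proposition \ref{prop:z}(2), $D$ is at most a constant plus eight terms of the form $|\Psi_K(z(u))|$. In each term the law of $z(u)$ is at most $C$ times the uniform law on $\ell_0\Z\cap[0,\ell_m)$. Since $\Psi_K$ is constant between consecutive multiples of $\ell_0$, Proposition \ref{prop:psi}(1) gives
\begin{equation}
\label{eq:D}
\E D^2\le CK .
\end{equation}

We now fix $b$ and consider the integers $i\in(b/2,b]$. As $\lambda_i\ge2^{i-1}$, we have $a(i)>\max(b,a_0)$ if $b_0$ is large. Call $i$ \emph{low} if $a(i)\le K$, and \emph{high} otherwise.

If $i$ is high, then $\lambda_i>\sqrt K$. Hence
\begin{equation}
\label{eq:high}
\sum_{i\text{ high}}Y_i(\delta,\delta')\ge\sum_{i\text{ high}}Y_i(\delta_0,\delta'_0)-\frac{2D}{\sqrt K}.
\end{equation}

If $i$ is low, let $I_i$ be the dyadic interval of length $N_{a(i)}$ that contains $\nu$. Let $\mathcal F_i$ be the $\sigma$-algebra generated by $I_i$ and the quadruple. Put
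\[
\zeta_i=\mathbf 1_{\{I_i\text{ is $1$-tight}\}}\bigl(U_i-\E(U_i\mid\mathcal F_i)\bigr).
\]
These variables are bounded, and $\E(\zeta_i\mid\mathcal F_i)=0$. For $i'<i$ we have $\mathcal F_i\subseteq\mathcal F_{i'}$, and so
\[
|\E\zeta_i\zeta_{i'}|\le\E\bigl(|U_i-\E(U_i\mid\mathcal F_{i'})|\,|\zeta_{i'}|\bigr)\le C\frac{\sqrt{a(i')}}{\lambda_i}\le C\frac{\lambda_{i'}}{\lambda_i}.
\]
The middle inequality uses Lemma \ref{lem:offset}(1) on $I_{i'}$, and the fact that $U_i$ is a $(C/\lambda_i)$-Lipschitz function of $(\delta,\delta')$. Therefore
\begin{equation}
\label{eq:zeta}
\E\Bigl(\sum_{i\text{ low}}\zeta_i\Bigr)^2\le Cb .
\end{equation}

On $\mathcal E_b$, the interval $I_i$ is $\eps$-tight and $A_{a(i)}(\delta,\delta')\ge\eta a(i)$. Lemma \ref{lem:U} then gives $\E(U_i\mid\mathcal F_i)\ge0$, so that $U_i\ge\zeta_i$. In other words, on $\mathcal E_b$ every low $i$ satisfies
\begin{equation}
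\label{eq:low}
Y_i(\delta,\delta')\ge25\eta+\zeta_i+200\eta\bigl(\|2\delta/\lambda_i\|-\tfrac14\bigr).
\end{equation}

Add \eqref{eq:high} to the sum of \eqref{eq:low} over the low $i$, and recall that $1/6\geq25\eta$. On $\mathcal E_b$ we obtain
\[
\eta b>A_b(\delta,\delta')\ge\frac{25\eta b}2-\Xi,
\]
where $\Xi$ is a random variable with $\E\Xi^2\le Cb$, by \eqref{eq:lln}, \eqref{eq:D} and \eqref{eq:zeta}. So $\mathcal E_b$ is contained in the event $\Xi>11\eta b$. Since $\eta$ depends only on $R$, Chebyshev's inequality gives \eqref{eq:goal}.

Thus $T\times T$ is not loosely Bernoulli. Chacon's transformation is weakly mixing and bounded, with $R=3$, so the theorem applies to it.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Burkholder} D. L. Burkholder, \emph{Distribution function inequalities for martingales}, Ann. Probab. 1 (1973).

\bibitem{delJunco} A. del Junco, \emph{A simple measure-preserving transformation with trivial centralizer}, Pacific J. Math. 79 (1978).

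\bibitem{JRS} A. del Junco, M. Rahe and L. Swanson, \emph{Chacon's automorphism has minimal self joinings}, J. Analyse Math. 37 (1980).

\bibitem{Feldman} J. Feldman, \emph{New $K$-automorphisms and a problem of Kakutani}, Israel J. Math. 24 (1976).

\bibitem{Ferenczi} S. Ferenczi, \emph{Systems of finite rank}, Colloq. Math. 73 (1997).

\bibitem{GaoHill} S. Gao and A. Hill, \emph{Bounded rank-1 transformations}, J. Anal. Math. 129 (2016).

\bibitem{Gerber} M. Gerber, \emph{A zero-entropy mixing transformation whose product with itself is loosely Bernoulli}, Israel J. Math. 38 (1981).

\bibitem{GPZ} O. Gurel-Gurevich, Y. Peres and O. Zeitouni, \emph{Localization for controlled random walks and martingales}, Electron. Commun. Probab. 19 (2014).

\bibitem{Hill} A. Hill, \emph{Centralizers of rank-1 homeomorphisms}, Ergodic Theory Dynam. Systems 34 (2014).

\bibitem{KR} A. Kanigowski and T. de la Rue, \emph{Product of two staircase rank one transformations that is not loosely Bernoulli}, J. Anal. Math. 143 (2021).

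\bibitem{Katok} A. B. Katok, \emph{Monotone equivalence in ergodic theory}, Izv. Akad. Nauk SSSR Ser. Mat. 41 (1977).

\bibitem{ORW} D. S. Ornstein, D. J. Rudolph and B. Weiss, \emph{Equivalence of measure preserving transformations}, Mem. Amer. Math. Soc. 37 (1982), no. 262.

\bibitem{PR} A. A. Prikhod'ko and V. V. Ryzhikov, \emph{Disjointness of the convolutions for Chacon's automorphism}, Colloq. Math. 84/85 (2000).

\bibitem{Ratner} M. Ratner, \emph{The Cartesian square of the horocycle flow is not loosely Bernoulli}, Israel J. Math. 34 (1979).

\end{thebibliography}

\end{document}
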